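\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{cor}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Propagation of Chaos for Hard Spheres with a Mean-Field Force:\\ the Vlasov--Boltzmann Equation for Long Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
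\maketitle

\begin{abstract}
We consider hard spheres on the torus $\T^3$ in the Boltzmann--Grad limit. The spheres also interact through a smooth long-range pair potential, and they move in an external potential $U(t,x)$. For each $U$ their motion is deterministic. We prove that the empirical distribution converges to the solution of the Vlasov--Boltzmann equation on every time interval on which this solution has a Gaussian bound. Nothing is assumed small. The convergence holds in probability with respect to the initial data and to $U$, which is drawn, independently of the size of the spheres, from a Gaussian measure of arbitrarily small amplitude on spatially smooth potentials. Along the way we derive, for long times, the Boltzmann equation in a prescribed non-focusing force field.
\end{abstract}

\section{Introduction}

A dilute gas whose molecules have a hard core and a weak long-range interaction should be described by the Vlasov--Boltzmann equation (VBE). The hard cores give the collision term, and the long-range part gives a self-consistent force. To derive the VBE from Newton's laws one has to prove propagation of chaos when both mechanisms act together.

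Each mechanism is understood separately. The Vlasov equation was derived by Braun and Hepp \cite{BH} and Dobrushin \cite{Do}. Lanford \cite{La} derived the Boltzmann equation for a fraction of the mean free time; see also \cite{GST}. Deng, Hani and Ma \cite{DHM1,DHM2} removed the restriction on the time and reached the whole lifespan of a regular solution. Their theorem has since been extended to short-range potentials \cite{OAI,DJW}. In these long-time results no force acts between collisions.

For the combined problem, Bastea, Esposito, Lebowitz and Marra \cite{BELM} identified the scaling and gave a formal derivation. Bonetto, Carlen, Esposito, Lebowitz and Marra \cite{BCELM} pointed out that a rigorous one was missing. They proved propagation of chaos for a model in which the collective force comes from a thermostat and the collisions are random and involve one particle at a time. Castorrini \cite{Ca} has recently treated the version of that model with fixed scatterers. We know of no derivation of the VBE from deterministic binary collisions beyond Lanford's time.

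There are two obstacles. Mean-field limits rest on the stability of trajectories, but a collision between spheres of diameter $\eps$ multiplies a perturbation by $1/\eps$. The collective force fluctuates by an amount of order $\eps$, so after a few collisions the true trajectories have nothing to do with those in the limiting force. The second obstacle appears only at long times. A force can focus: in a harmonic well, two particles that leave the same point meet again half a period later, whatever their velocities.

In this paper we show that both obstacles disappear for a typical external potential, and we derive the VBE on the whole lifespan of its solution. The potential is macroscopic and common to all particles. The dynamics stays Hamiltonian and the Gibbs entropy is conserved, so the chaos has to come from the initial data.

Following \cite{BCELM}, we compare the system with an auxiliary one driven by a prescribed force. We compare the laws of the two forces, not the trajectories. This uses Girsanov's theorem for a common noise, a device that appears for mean-field diffusions in \cite{CJ}. Most of the work then concerns the driven system, to which \cite{DHM1,DHM2} do not apply. From those papers we take the division of time into slabs, with polylogarithmic cutoffs on the size of clusters. We use a partially centered form of the correlation errors of \cite{PS,PPS}. Our way of multiplying the probabilities of several contacts is close to the exposure argument of \cite{OAI}. In place of a combinatorial analysis of recollisions we use a weak damping of slow pairs and a dispersive estimate in the spirit of \cite{Il,CKSTT}.

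\subsection{The particle system}

We write $z=(x,v)\in\T^3\times\R^3$ and $\jb v^2=1+|v|^2$. The spheres have diameter $\eps$, and $\mu=\eps^{-2}$. Fix $T>0$ and an even function $\phi\in C^\infty(\T^3)$. Let $\cX=C([0,T];C^3(\T^3))$, normed by the largest derivative of order at most three. Given $U\in\cX$, the motion between collisions is
\begin{equation}\label{motion}
\dot x_i=v_i,\qquad \dot v_i=-\nabla U(t,x_i)-\frac1\mu\sum_{j=1}^N\nabla\phi(x_i-x_j).
\end{equation}
When two spheres meet with line of centers $\omega$, their velocities $v,w$ become
\[
v'=v+((w-v)\cdot\omega)\,\omega,\qquad w'=w-((w-v)\cdot\omega)\,\omega .
\]
The flow preserves volume. It is defined, with finitely many collisions, all binary and non-grazing, for almost every initial state. The usual proof of this \cite{Al,GST} is not affected by a smooth force.

Let $f_0\ge0$ satisfy $f_0+|\nabla_{x,v}f_0|\le Ce^{-c|v|^2}$ for some $C,c>0$. Its mass is arbitrary, so the mean free time may be as short as we like. The initial configuration $Z(0)$ is a Poisson process of intensity $\mu f_0$, conditioned to have no overlapping spheres. The empirical distribution is
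\[
\pi_t=\frac1\mu\sum_{i=1}^N\delta_{z_i(t)} .
\]
For a function $H$ of two particles put
\begin{equation}\label{coll}
\cC_\eps H(x,v)=\int_{S^2\times\R^3}((w-v)\cdot\omega)_+\big[H(x,v',x+\eps\omega,w')-H(x,v,x-\eps\omega,w)\big]\,d\omega\,dw .
\end{equation}
With $*$ denoting convolution with the spatial density, the VBE is
\begin{equation}\label{VBE}
\partial_tf+v\cdot\nabla_xf-\nabla(U+\phi*f)\cdot\nabla_vf=\cC_0(f\otimes f),\qquad f(0)=f_0 .
\end{equation}
Solutions are understood along characteristics. Let $\Omega$ be the set of $U\in\cX$ for which \eqref{VBE} has a solution on $[0,T]$ with $|f|\le Ce^{-c|v|^2}$ for some $C,c>0$. The following is proved in the appendix.

\begin{lm}\label{open}
The set $\Omega$ is open. For $U\in\Omega$ the solution $f^U$ is unique, and $|f^U|+|\nabla_{x,v}f^U|\le Ce^{-c|v|^2}$ with constants locally uniform in $U$. The map $U\mapsto f^U\in L^\infty_tL^1_{x,v}$ is continuous.
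\end{lm}

We now say what a typical potential is. Let $(e_n)_{n\in\mathbb Z^3}$ be the real Fourier basis. Let $\xi_n$ be independent stationary Ornstein--Uhlenbeck processes, $d\xi_n=-\xi_ndt+dB_n$. Choose $a_n>0$, decaying faster than any power, such that
\begin{equation}\label{an}
\sum_n\jb n^2|\hat\phi(n)|^2a_n^{-2}<\infty,\qquad\text{and put}\qquad \xi(t,x)=\sum_na_n\xi_n(t)e_n(x).
\end{equation}
For instance, $a_n=\sigma(|\hat\phi(n)|^{1/2}+e^{-|n|})$ will do for any $\sigma>0$. The field $\xi$ is continuous in $t$ and $C^\infty$ in $x$, and it does not depend on $\eps$. Let $\dist$ be the bounded Lipschitz distance between finite measures. Our main result is the following.

\begin{thm}\label{main}
Let $U_0\in\cX$, and let $U=U_0+\xi$ be independent of $Z(0)$. Then for every $\eta>0$,
\[
\lim_{\eps\to0}\ \sup_{0\le t\le T}\ \PP\big\{U\in\Omega,\ \dist(\pi_t,f^U_t)>\eta\big\}=0 .
\]
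\end{thm}

This law of large numbers is the usual form of propagation of chaos: given $U$, finitely many particles picked at random become independent, with law proportional to $f_t^U$. If $U_0\in\Omega$, the event $U\in\Omega$ has positive probability, and this probability tends to one with $\sigma\to0$ in the example above. In particular every Gaussian-bounded solution, including those with no external field, is a limit of deterministic dynamics.

\begin{cor}\label{corol}
For every $U_0\in\Omega$ there are non-random potentials $U_\eps\to U_0$ in $\cX$ such that, for the dynamics \eqref{motion} with $U=U_\eps$, $\int_0^T\dist(\pi_t,f_t^{U_0})\,dt\to0$ in probability.
\end{cor}

We do not prove convergence for one prescribed potential, such as $U=0$ exactly, when $\phi\ne0$.

\section{The driven process}

In the \emph{driven process} the spheres collide as before, but between collisions they feel only a prescribed force $F=-\nabla\Psi$ with $\Psi\in\cX$. A solution of \eqref{motion} is a trajectory of the driven process for
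\begin{equation}\label{Psi}
\Psi=U+\phi*\pi_t .
\end{equation}
In both processes the trajectory is therefore the same function of the pair $(Z(0),\Psi)$. Let $\PP$ be the law of this pair when $U=U_0+\xi$ and $\Psi$ is given by \eqref{Psi}. Let $\QQ$ be its law when $\Psi=U_0+\xi$ is independent of $Z(0)$.

\subsection{Comparison of the two processes}

\begin{lm}\label{entropy}
The relative entropy of $\PP$ with respect to $\QQ$ is bounded uniformly in $\eps$. Hence $\PP(G)\le C/\log(1/\QQ(G))$ for every event $G$.
\end{lm}

\begin{proof}
Under $\PP$ we have $\Psi=U_0+\sum a_n(\xi_n+\eta_n)e_n$, where $\eta_n=a_n^{-1}\int(\phi*\pi_t)e_n\,dx$. Positions do not jump at collisions, so $\eta_n$ is Lipschitz in time, and
\[
|\eta_n|+|\dot\eta_n|\le C\jb n\,|\hat\phi(n)|\,a_n^{-1}\,\frac1\mu\sum_i\jb{v_i(t)} .
\]
Collisions conserve energy, which gives
\[
\frac1\mu\sum_i\jb{v_i(t)}\le\frac1\mu\Big(N\sum_i\jb{v_i(0)}^2\Big)^{1/2}+\frac{TN}\mu\Big(\|U\|+\frac{CN}\mu\Big).
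\]
The right side is bounded in $L^2$, since the initial correlation functions are dominated by those of the Poisson process. Given $Z(0)$, the shift $\eta$ is adapted to $\xi$ and $\eta(0)$ is not random. By Girsanov's theorem the relative entropy is at most
\[
\EE\sum_n\Big(\eta_n(0)^2+\frac12\int_0^T(\dot\eta_n+\eta_n)^2dt\Big),
\]
which is bounded by \eqref{an}. The last statement is the entropy inequality.
\end{proof}

It thus suffices to study the driven process. Throughout we put
\[
V=\exp\sqrt{\log(1/\eps)},\qquad \kappa=\eps^{1/8},\qquad\alpha=10^{-5}.
\]
Note that $V$ exceeds every power of $\log(1/\eps)$, while $V^C=\eps^{-o(1)}$.

Suppose $\|\Psi\|\le K_0$, where $K_0\ge1$, and put $\gamma=1+K_0$. Let $X(u;s,x,w)$ be the position at time $u\le s$ on the characteristic that passes through $(x,w)$ at time $s$. For $s-u\le1/\gamma$ we have
\begin{equation}\label{short}
|\partial_wX-(u-s)I|\le(s-u)/2 .
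\end{equation}
Given $s$, $x$ and an affine plane $\Pi\subset\R^3$, call $w\in\Pi$ \emph{degenerate} if $|w|\le V$ and
\[
|\partial_wX(u;s,x,w)\,e|\le\kappa
\]
for some $u\in[0,s-1/\gamma]$ and some unit vector $e$ parallel to $\Pi$. We call $\Psi$ \emph{non-focusing} if, for all $s,x,\Pi$, the degenerate points have area at most $\eps^\alpha$.

\begin{prop}\label{NF}
For every $K_0$, $\ \QQ\{\|\Psi\|\le K_0,\ \Psi\text{ is not non-focusing}\}\to0$ as $\eps\to0$.
\end{prop}

It is convenient to compare the driven process with the solution of the Boltzmann--Enskog equation
\begin{equation}\label{enskog}
\partial_tg+v\cdot\nabla_xg+F\cdot\nabla_vg=\cC_\eps(g\otimes g),\qquad g(0)=f_0 .
\end{equation}

\begin{thm}[The driven process]\label{driven}
Let $\Psi$ be non-random and non-focusing, with $\|\Psi\|\le K_0$. Suppose that \eqref{enskog} has a solution on $[0,t_*]\subset[0,T]$ with $|g|\le K_0e^{-\beta\jb v^2}$. Then, for $t\le t_*$ and measurable $\chi$ with $|\chi|\le1$,
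\[
\EE\min\Big(1,\Big|\int\chi\,d\pi_t-\int\chi\,g_t\,dz\Big|\Big)\le\eps^{\alpha/40},
\]
provided $\eps$ is smaller than a constant depending only on $K_0$, $\beta$ and $T$.
\end{thm}

For $\Psi=0$, which is non-focusing, this is a form of the law of large numbers of \cite{DHM2}.

\section{Proof of Theorem \ref{driven}}

We subtract $g$ from the correlation functions in some of the variables, and call the corresponding particles \emph{centered}. We then solve the hierarchy backwards in time. Apart from terms which grow only exponentially in $T$, the hierarchy creates new centered particles. A centered particle contributes almost nothing unless it meets another particle, and we shall show that such a meeting costs a power of $\eps$. This is why the expansion converges for long times.

The argument could fail if particles stayed close to each other for long. Fast pairs cannot do so, by a dispersive estimate, and we suppress slow pairs by a damping that removes little mass. A cutoff on the size of clusters keeps the number of particles in the expansion below $V$.

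In this section $C$ depends only on $K_0,\beta,T$, and $\eps$ is small. We put $\cE(Z)=\sum_i\jb{v_i}^2$, $\beta_*=\beta e^{-3\gamma T}$, and
\[
h=\eps^{39/40},\qquad R=\eps^{19/20},\qquad\nu=\eps^{2/5},\qquad\lambda=\eps^{-1/40}.
\]
Two particles form a \emph{slow pair} if $|x_i-x_j|\le R$ and $|v_i-v_j|\le\nu$. We write $1_S(z_i,z_j)$ for the indicator of this condition, and $n(Z)$ for the number of slow pairs in $Z$. Note that
\begin{equation}\label{scales}
\lambda\mu^2R^3\nu^3=\eps/h=\eps^{1/40},\qquad R/\nu^2=\eps^{3/20},\qquad Vh\ll R,\qquad Vh^2\ll\eps .
\end{equation}

\subsection{Three technical lemmas}

A \emph{cluster} in a time interval $I$ is a connected component of the graph of the collisions that occur in $I$. For a set $Y$ of particles evolving by themselves during $I$, put
\[
\Phi(Y,I)=b\,e^{\gamma|I|}\min_I\cE(Y)+D_0|I|\,|Y| .
\]

\begin{lm}[Clusters]\label{cluster}
For $y\ge1$ there is $D_0=D_0(y,\beta_*)$ such that the following holds for all $b\ge\beta_*$. Let $Z$ be the state of $j$ particles at one endpoint of $I$. Let $\mathcal K_n$ be the set of states $Z'$ of $n$ further particles at that endpoint for which, when the $j+n$ particles evolve by themselves during $I$, every cluster contains one of the first $j$. Then
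\[
\sum_{n\ge0}\frac{(y\mu)^n}{n!}\int_{\mathcal K_n}e^{-\Phi}\,dZ'\le e^{-b\cE(Z)} .
\]
\end{lm}

\begin{proof}
Measure the time $u$ from the given endpoint. Since $|d\cE/du|\le(\gamma-1)\cE$,
\begin{equation}\label{dPhi}
\partial_u\Phi(Y,[0,u])\ge b\,\cE(Y(u))+D_0|Y| .
\end{equation}
Also, $\Phi$ of a union of two groups that have not yet collided is at least the sum of their $\Phi$'s.

Restrict the sum to $n\le n_*$, call it $S(u)$ when $I=[0,u]$, and argue by induction on $n_*$. We have $S(0)=e^{-b\cE(Z)}$. The set $\mathcal K_n$ increases with $u$. A configuration enters it when a particle $i$ of the group connected to $Z$ hits a particle $*$ of the remaining particles, which form a single cluster. Parametrize that cluster by its state at time $u$, using Liouville's theorem. The variable $z_*$ carries the flux measure $\eps^2|(v_*-v_i)\cdot\omega|\,d\omega\,dv_*\,du$. The sum over the rest of the cluster is at most $e^{-b\jb{v_*}^2}$, by the induction hypothesis with $j=1$ at the endpoint $u$. As $\mu\eps^2=1$, the weight of a group $Y$ produces new weight at a relative rate at most
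\[
y\sum_{i\in Y}\int|(v_*-v_i)\cdot\omega|\,e^{-b\jb{v_*}^2}d\omega\,dv_*\le Cy\sum_{i\in Y}\jb{v_i}\le b\,\cE(Y(u))+D_0|Y| ,
\]
if $D_0$ is large. By \eqref{dPhi}, $S$ does not increase.
\end{proof}

\begin{lm}[Dispersion]\label{morawetz}
Consider at most $V$ particles, with speeds at most $V$, moving in the force $F$ during a subinterval of $[0,T]$. Some pairs collide as hard spheres, and others may pass through each other. Then the jumps of the velocities have total size at most $V^C$. The total time during which some pair has $|x_i-x_j|\le R$ and $|v_i-v_j|\ge\nu$ is at most $V^CR/\nu^2$.
\end{lm}

\begin{proof}
Let $r\in\{\eps,R\}$. Take a smooth even periodic function $G$, equal to $\sqrt{r^2+|x|^2}$ for $|x|\le1/4$, such that $|\nabla G|\le C$ and $\nabla^2G\ge-C$. For $|x|\le r$ we have $\nabla^2G\ge c/r$. The quantity
\[
M=\sum_{i,j}\nabla G(x_i-x_j)\cdot(v_i-v_j)
\]
is bounded by $CV^3$. Between collisions,
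\[
\dot M\ge\frac cr\sum_{|x_i-x_j|\le r}|v_i-v_j|^2-CV^4 .
\]
At a collision with $x_i-x_k=\eps\omega$, the velocity $v_i$ jumps by $q\omega$ with $q>0$, and $v_k$ by $-q\omega$. Then $M$ jumps by
\[
2q\sum_j\omega\cdot\big(\nabla G(x_i-x_j)-\nabla G(x_k-x_j)\big)\ge2q\Big(\frac{c\eps}r-CV\eps\Big)\ge\frac{cq\eps}r .
\]
Here the positive term comes from $j=k$. The choice $r=\eps$ gives the first claim, and $r=R$ gives the second.
\end{proof}

\begin{lm}[Hitting a given path]\label{hit}
Fix $s$, $x$ and a plane $\Pi$. Let a target particle be given on a subinterval of $[0,s]$. Suppose that it has speed at most $V$ and moves in the force $F$, except for velocity jumps of total size at most $V^C$. Consider the $w\in\Pi$ with $|w|\le V$ for which the characteristic through $(s,x,w)$ either
\begin{itemize}
\item[(a)] forms a slow pair with the target at some time, or
\item[(b)] comes within distance $\eps$ of the target at some time $u\le s-h$.
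\end{itemize}
These $w$ have area at most $V^C\eps^\alpha$.
\end{lm}

\begin{proof}
Let $\tilde v(u)$ be the velocity at time $s$ on the characteristic through the state of the target at time $u$. This is a step function of total variation at most $V^C$, so its range is covered by $V^C/\nu$ balls of radius $\nu$. In case (a), $w$ is within $C\nu$ of that range. This gives area at most $V^C\nu$.

In case (b), there is a time $u$ on a grid of mesh $\eps$ at which $X(u;s,x,w)$ is within $CV\eps$ of a point determined by the target. Suppose first that $s-u\le1/\gamma$. By \eqref{short}, counting the $CV^3$ relevant periodic images, such $w$ have area at most $V^C\eps^2/(s-u)^2$. The sum over the grid is at most $V^C\eps/h$.

For earlier $u$, discard the degenerate $w$, which have area at most $\eps^\alpha$. Cover the others by $CV^2/\kappa^2$ discs of radius $c\kappa$ centered at non-degenerate points. Since $|\partial_w^2X|\le C$, on each disc $|X(w)-X(\tilde w)|\ge\kappa|w-\tilde w|/2$. Each disc thus contributes at most $(CV\eps/\kappa)^2$. The sum over the discs and the grid is at most $V^C\eps/\kappa^4=V^C\eps^{1/2}$.
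\end{proof}

\subsection{The modified measure}

We shall choose a constant $K\ge2K_0$, and then a step $\tau=T/k_*$ with $k_*$ an integer, both independent of $\eps$. Put $t_k=k\tau$, and call $[t_k,t_{k+1}]$ slab $k$. Let
\[
\beta_k=\beta e^{-3\gamma t_k},\quad\beta_k'=\beta_ke^{-\gamma\tau},\qquad J_{k_*}=\lceil\log\mu\rceil,\quad J_k=J_{k+1}^6,\quad n_k=J_{k+1}^2,\quad\Lambda_k=J_{k+1}^3 .
\]
These integers are powers of $\lceil\log\mu\rceil$, so they are much smaller than $V$.

We define a measure $W(t)$, dominated by the law of the process at time $t$. It starts as the initial law. At each time $t_k$ we delete the configurations that will have a cluster of more than $\Lambda_k$ particles in slab $k$. Inside the slabs we transport $W$ by the flow and damp it by the factor $\exp(-\lambda\int n(Z(u))\,du)$. Let $\rho_j(t)$ be the correlation functions of $W(t)$, divided by $\mu^j$. They vanish on overlapping configurations, and $\rho_0\le1$ is the total mass.

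We shall prove by induction that, as long as $t_k\le t_*$,
\begin{equation}\label{Hk}
\rho_j(t_k^-,Z)\le K^je^{-\beta_k\cE(Z)}\qquad\text{for }j\le J_k .\tag{$H_k$}
\end{equation}
This holds for $k=0$, because $\rho_j(0^-)\le f_0^{\otimes j}$.

\begin{lm}\label{apriori}
Assume $(H_k)$ and $\tau D_0(6K,\beta_*)\le1$. Then for $j\le3n_k$ and $t$ in slab $k$,
\begin{gather}
\rho_j(t,Z)\le(3K)^je^{-\beta'_k\cE(Z)},\label{ap1}\\
0\le\rho_j(t_k^-,Z)-\rho_j(t_k^+,Z)\le C\mu\,2^{-\Lambda_k}(6K)^je^{-\beta'_k\cE(Z)} .\label{ap2}
\end{gather}
\end{lm}

\begin{proof}
Take $b=\beta'_k$ and $y=6K$ in Lemma \ref{cluster}. For $m\le J_k$ and $I=[t_k,t]$, $(H_k)$ gives $\rho_m(t_k^-)\le(3K)^me^{-\Phi}$. The clusters in $I$ of $j$ given particles contain at most $j\Lambda_k$ particles, and they evolve by themselves. Summing over the possible clusters and using Liouville's theorem,
\[
\rho_j(t,Z)\le\sum_{n\le j\Lambda_k}\frac{\mu^n}{n!}\int_{\mathcal K_n}(3K)^{j+n}e^{-\Phi}dZ' .
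\]
This gives \eqref{ap1}.

In a deleted configuration, consider the first time at which a cluster has more than $\Lambda_k$ particles. This cluster and those of the $j$ given particles together contain between $\Lambda_k$ and $(j+2)\Lambda_k\le J_k$ particles, which have evolved by themselves. If the large cluster contains none of the given particles, add one of its particles to them and integrate over it, at a cost $C\mu$. Now apply Lemma \ref{cluster} at the endpoint $t_k$, with $I$ the whole slab. Only terms with $n\ge\Lambda_k-j-1$ occur, and each has a spare factor $2^{-n}$. This gives \eqref{ap2}.
\end{proof}

\subsection{The expansion}

For a set $Y$ of labels, let $D_u$ be the derivative along the hard-sphere flow of $Y$. Let $\cC^i$ be the operator \eqref{coll} acting on particle $i$ and a new particle $*$. Inside a slab,
\begin{equation}\label{bbgky}
D_u\rho_Y=\sum_{i\in Y}\cC^i\rho_{Y\cup*}-\lambda n(Z_Y)\rho_Y-\lambda\mu\sum_{i\in Y}\int1_S(z_i,z_*)\rho_{Y\cup*}\,dz_*-\frac{\lambda\mu^2}2\iint1_S\,\rho_{Y\cup\{*,**\}}\,dz_*dz_{**}.
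\end{equation}
This is the BBGKY hierarchy with the damping added. To obtain it, sum over all $|Y|$-tuples a test function that is constant along the flow of $Y$, and count the collisions with outside particles by the flux formula. Our identities and bounds hold along almost every trajectory. This suffices, since by the same formula the operations below (scattering, adding or deleting a particle) respect null sets of trajectories. See \cite{Si} for these points when $F=0$.

A \emph{state} consists of a set $A$ of \emph{centered} particles and a disjoint set $B$ of \emph{plain} particles, with their positions and velocities. To it we associate
\[
E_{A,B}=\sum_{H\subset A}(-1)^{|H|}\,g^{\otimes H}\,\rho_{(A\cup B)\setminus H}.
\]
For a label $i\notin A\cup B$ we have the identity
\begin{equation}\label{release}
E_{A\cup i,B}=E_{A,B\cup i}-g(z_i)E_{A,B}.
\end{equation}

We move a state backwards in time, the plain particles as hard spheres and the centered ones along characteristics. From now on words such as ``next'' refer to this direction of time. Two particles \emph{touch} if they form a slow pair, or overlap, or are at distance $\eps$ and not moving apart. Whenever centered particles touch other particles, we \emph{release} all of them by \eqref{release}: each either becomes plain or is deleted. Terms in which two plain particles overlap vanish.

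As long as no centered particle touches, the motion agrees with the hard-sphere flow of each set $(A\cup B)\setminus H$. Then \eqref{bbgky} and \eqref{enskog} give
\begin{align}
D_uE_{A,B}={}&\sum_{i\in A\cup B}\cC^i\big[g(z_*)E_{A,B}+E_{(A\setminus i)\cup*,\,B\cup i}\big]-\lambda n(Z_B)E_{A,B}\notag\\
&-\lambda\mu\sum_{i\in A\cup B}\int1_S(z_i,z_*)E_{A\setminus i,\,B\cup\{i,*\}}\,dz_*-\frac{\lambda\mu^2}2\iint1_S\,E_{A,B\cup\{*,**\}}\,dz_*dz_{**}.\label{hier}
\end{align}
Indeed, for $i\in B$ the collision term is $\cC^iE_{A,B\cup*}$, to which we apply \eqref{release}. For $i\in A$ it is $\cC^i[E_{A\setminus i,B\cup\{i,*\}}-g(z_i)g(z_*)E_{A\setminus i,B}]$, and we apply \eqref{release} twice.

We iterate the integral form of \eqref{hier}. This writes $E_{A,B}(t)$ as an integral over \emph{histories}, in which three kinds of \emph{events} occur.
\begin{itemize}
\item A \emph{scattering} comes from the gain part of $\cC^i[g(z_*)E_{A,B}]$. The velocity of $i$ changes. The loss part of this term is kept as an exponential factor.
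\item A \emph{birth} comes from either part of the second term. A centered child appears at distance $\eps$ from its parent $i$, moving away from it. The parent is plain afterwards.
\item An \emph{insertion} comes from the last two terms. One or two plain particles appear.
\end{itemize}
Scatterings, and births from a centered parent, are called \emph{ordinary}. The other events are called \emph{extra}.

Let $t\le t_*$ lie in slab $\ell$, and assume $(H_k)$ for $k\le\ell$. Start from a state with at most $J_{\ell+1}$ particles. We stop a history if it has its $n_k$-th event in slab $k$, or if $\cE$ exceeds $V^2$. On crossing $t_k$ we replace $\rho(t_k^+)$ by $\rho(t_k^-)$, and leave the difference as an error. A history has at most $3n_k$ particles in slab $k$. If $k<\ell$, it has at most $J_{k+1}$ particles before it enters slab $k$. Histories that reach time $0^-$ are called \emph{complete}. They have at most $V$ events and $V$ particles, and all their speeds are at most $V$.

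\medskip
\noindent\emph{Weights.} We measure $E_{A,B}(u)$ against
\[
\cW_u=(2e^{C_2u})^{|A|}\prod_{i\in A\cup B}K_0e^{C_1u}e^{-b(u)\jb{v_i}^2},\qquad b(u)=\beta_{\ell+1}e^{\gamma(t-u)} .
\]
In slab $k\le\ell$ we have $\beta_*\le b(u)\le\beta_k'e^{-\gamma\tau}$. Collisions leave $\cW_u$ unchanged, and along characteristics $\frac d{du}(b\jb v^2)\le-b\jb v^2$.

Take absolute values in the expansion of $E_{A,B}/\cW$. Energy conservation shows that the rate of scattering of particle $i$, and the size of its loss factor, are at most $C_0\jb{v_i}$ with $C_0=C_0(K_0,\beta_*)$. We choose $C_1$ such that $2C_0\jb v\le\beta_*\jb v^2/2+C_1$, and set
\[
K=2K_0e^{C_1T}.
\]
Births from a centered parent $i$ then have rate at most $CK\jb{v_i}$. We choose $C_2$ so that this is at most $\beta_*\jb{v_i}^2/2+C_2$. Births from a plain parent have rate at most $C\jb{v_i}$, and by \eqref{scales} insertions have total rate at most $C\eps^{1/40}$. Each of the two terms of a release has relative weight at most $1/2$, so a release is dominated by the toss of a fair coin. Between events the weight decays at least at the \emph{killing rate}
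\begin{equation}\label{kill}
\lambda n(Z_B)+\sum_{i\in A\cup B}k_i,\qquad k_i=\tfrac12\beta_*\jb{v_i}^2+C_0\jb{v_i}+C_21_{i\in A}.
\end{equation}
These rates and coins define a positive measure on histories, which we call their \emph{mass}. The ratio $|E_{A,B}(t)|/\cW_t$ is at most the integral, with respect to the mass, of the corresponding ratio at the end of the history. The main point of our choices is that
\begin{equation}\label{submarkov}
\text{the rate of ordinary events of particle $i$ is at most $k_i$.}
\end{equation}

\begin{lm}\label{remainder}
If $\tau$ is small enough, depending only on $K_0,\beta,T$, the stopped histories and the errors at the times $t_k$ contribute at most $\eps$ to $|E_{A,B}(t)|/\cW_t$.
\end{lm}

\begin{proof}
Let $D\ge1$, and suppose there are at most $m$ particles, $m\ge1$. Then $D$ times the total rate of events exceeds the killing rate by at most $C_3D^2m$. So, even if every event is given an additional factor $D$, the mass grows by at most $\exp(C_3D^2m|I|)$ during an interval $I$.

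By \eqref{ap1}, the ratio at the end of a history stopped in slab $k$ is at most $(3K)^{3n_k}e^{-\beta_*\gamma\tau\cE}$. Take $D=2e(3K)^3$. Choose $\tau$ so that $3C_3D^2\tau\le1$ and Lemma \ref{apriori} applies. We use this $D$ in slab $k$, and $D=1$ elsewhere. The histories stopped by their $n_k$-th event contribute at most
\[
(3K)^{3n_k}D^{-n_k}e^{n_k}e^{CJ_{k+1}}=2^{-n_k}e^{CJ_{k+1}} .
\]
Those stopped by the energy contribute at most $e^{CJ_0-\beta_*\gamma\tau V^2}$. By \eqref{ap2}, the error at $t_k$ is at most $C\mu2^{-\Lambda_k}e^{Cn_k}$. All three are smaller than any power of $\eps$.
\end{proof}

\subsection{Estimate on the complete histories}

We first bound the ratio at time $0^-$, by the computation also used in \cite{OAI}. Let $I_i$ be the indicator that an independent copy of $Z(0)$ has a particle within distance $\eps$ of $x_i$. On non-overlapping configurations $\rho_Y(0^-)=f_0^{\otimes Y}\EE\prod_{i\in Y}(1-I_i)$, so that
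\[
|E_{A,B}(0^-)|\le f_0^{\otimes(A\cup B)}\,\EE\prod_{i\in A}I_i .
\]
At least $|A|/125$ of the balls around the centered particles are disjoint, and $\mu\eps^3=\eps$. Therefore
\begin{equation}\label{initial}
|E_{A,B}(0^-)|\le(C\eps)^{|A|/125}\,\cW_0 .
\end{equation}

To count the small factors, we let each centered particle carry a \emph{mark}. A birth from a plain parent creates a new mark. A birth from a centered parent passes the mark to the child. A mark ends when its carrier is released or is made plain by an insertion. Let $p$ be the number of marks in a history plus the number of insertions. There are at most $p$ extra events.

\begin{prop}\label{complete}
Suppose that at time $t$ either
\begin{itemize}
\item[(I)] $A=\emptyset$, or
\item[(II)] $A=\{1,2\}$, $B=\emptyset$, and the mass is integrated against $\cW_t\,dz_1dz_2$ over $|x_1-x_2|>R$.
\end{itemize}
Then the complete histories with a given $p\ge1$ contribute at most $(V^C\eps^{\alpha/14})^p$. In case (I), those with $p=0$ contribute at most $1$.
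\end{prop}

\begin{proof}
The last claim follows from \eqref{submarkov} and \eqref{initial}. Let $p\ge1$.

\medskip
\noindent\emph{Step 1: how a mark can end.} Call an event \emph{rare} if
\begin{itemize}
\item it is an insertion, or a birth with $(w-v)\cdot\omega\le\eps$; or
\item it occurs within time $h$ of the previous event, or of $t$; or
\item two particles are within distance $R$ just before it.
\end{itemize}
The \emph{last flight} of a mark is the motion of its carrier after the last birth or scattering that involves the mark, or after time $t$ if there is none. A mark is \emph{accidental} if its last flight ends with a slow pair, or with a contact at least a time $h$ after its start.

Consider a last flight that ends with a contact or overlap in less than a time $h$. We claim that its starting event or the next event is rare. Suppose not. Then no event occurs during the flight, and since $Vh\ll R$, only the parent can come near the carrier. The parent suffers no collision. The distance between the two starts at $\eps$, with derivative larger than $\eps$. Its second derivative is at least $-K_0$ times the distance, so its derivative stays above $\eps-CVh^2>0$. Hence there is no contact. For a flight that starts at time $t$, the same argument uses $|x_1-x_2|>R$.

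Let $p_1$ be the number of marks that survive to time $0$, $p_2$ the number of accidental marks, and $p_3$ the number of rare events. The claim charges at most three marks to each rare event. An insertion counts once in $p$ and ends at most one mark by making its carrier plain. So $p\le p_1+p_2+5p_3$, and one of $p_1,p_2,p_3$ is at least $p/7$.

We number the events in the order in which they occur, and fix the numbers of the extra events. There are at most $V^{Cp}$ choices.

\medskip
\noindent\emph{Step 2: $p_1\ge p/7$ or $p_3\ge p/7$.} Condition on the history up to some event. By \eqref{submarkov}, the continuations in which the next event is ordinary, or there is no next event, have mass at most $1$. Those with an arbitrary next event have mass at most $V^C$. Together with \eqref{initial}, this bounds the contribution of $p_1\ge p/7$ by $(V^C\eps^{1/875})^p$.

The continuations with a rare next event have mass at most $V^C\eps^{1/40}$. This is clear for the first two kinds of rare event. For the third, suppose two particles are within distance $R$. If their relative speed exceeds $\nu$, we apply Lemma \ref{morawetz} between consecutive releases; such times have measure at most $V^CR/\nu^2$. Otherwise they form a slow pair, so both are plain and the killing rate is at least $\lambda$. Such times contribute at most
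\[
V^C\int1_{n(Z_B)\ge1}\,e^{-\lambda\int n(Z_B)}\,du\le V^C/\lambda .
\]
Fixing the numbers of $\lceil p/7\rceil$ rare events, we bound the contribution of $p_3\ge p/7$ by $(V^C\eps^{1/280})^p$.

\medskip
\noindent\emph{Step 3: $p_2\ge p/7$.} For each accidental mark, choose a particle whose touch makes it accidental, and call it the \emph{witness}. If the witness carries an accidental mark at that moment, draw an arrow from the first mark to the second. Arrows join marks that end together. At most one arrow leaves each mark, and there are no loops. Deleting one mark from each cycle leaves at least half of the marks, and no cycles. We can therefore select $L=\lceil p/14\rceil$ last flights and label them $1,\dots,L$, in the order in which they end, so that the witness of flight $r$ is not one of the flights $r,\dots,L$. We fix the numbers of their starting events, again in at most $V^{Cp}$ ways.

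We next dominate the mass by a probability. Call the extra events and the starting events of the selected flights \emph{prescribed}. For speeds at most $V$, the kernel of a prescribed event is at most $V^C$ times a probability kernel, with a uniformly distributed time and a uniformly chosen parent. For a starting event we can arrange the following. \emph{Given all the other parameters of the event, the initial velocity of the flight is uniform on a disc of radius $V$ in some plane, and it influences nothing else in the event.}

For the loss part of a birth, and for flights starting at time $t$, this velocity is a free variable with bounded density, and we slice $\R^3$ into parallel planes. For the gain part of a birth we use Carleman's identity
\[
((w-v)\cdot\omega)_+\,d\omega\,dw=\frac{dv'\,dS(w')}{|v'-v|},\qquad w'\in v+(v'-v)^\perp,
\]
where $dS$ is area. The parent's new velocity $v'$ determines $\omega$, hence the position of the child, and the child's velocity $w'$ ranges over a plane. For a scattering, integration over $w'$ shows that $v'$ has density at most $C/|v'-v|$. This density is a mixture of the area measures on the planes through $v$.

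We generate all the other events by the Markov jump process with the ordinary rates, and allow none on a selected flight. By \eqref{submarkov} this only increases the density of the histories under consideration. We stop the process if its number of events, its number of particles or one of its speeds exceeds $V$.

The mass is now at most $V^{Cp}$ times a probability. The process is a function of $L$ independent points $\zeta_1,\dots,\zeta_L$, uniform in a standard disc, which give the initial velocities of the selected flights, and of further independent randomness $\zeta_0$.

Let $\mathcal P_r$ be the process in which the flights $r,\dots,L$ are omitted as soon as they start. It depends only on $\zeta_0,\dots,\zeta_{r-1}$. A selected flight influences nothing until it ends. So on the histories under consideration, $\mathcal P_r$ agrees with the full process, apart from the omitted flights, until flight $r$ ends. In particular it determines the starting time, the starting point and the plane of flight $r$, and it contains the witness.

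Let $G_r$ be the event that flight $r$ satisfies (a) or (b) of Lemma \ref{hit} with some particle of $\mathcal P_r$ as target. It depends only on $\zeta_0,\dots,\zeta_r$, and our histories lie in $G_1\cap\dots\cap G_L$. By Lemma \ref{morawetz}, applied between consecutive events and releases, each of the at most $V^C$ particles of $\mathcal P_r$ is an admissible target. Lemma \ref{hit} then gives
\[
\mathrm{Prob}\,(G_r\mid\zeta_0,\dots,\zeta_{r-1})\le V^C\eps^\alpha .
\]
Multiplying these bounds, we find that $p_2\ge p/7$ contributes at most $(V^C\eps^{\alpha/14})^p$.
\end{proof}

\subsection{Proof of Theorem \ref{driven}}

Assume $(H_k)$ for $k\le\ell$, and take $t=t_{\ell+1}\le t_*$, $A=\emptyset$ and $1\le|B|=j\le J_{\ell+1}$. By Lemma \ref{remainder} and Proposition \ref{complete},
\[
\rho_j(t_{\ell+1}^-)\le\Big(1+\eps+\sum_{p\ge1}(V^C\eps^{\alpha/14})^p\Big)\cW_t\le2\Big(\frac K2\Big)^je^{-\beta_{\ell+1}\cE}.
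\]
This implies $(H_{\ell+1})$ and closes the induction.

Now let $t\le t_*$ be arbitrary. Case (II) of Proposition \ref{complete} and Lemma \ref{remainder}, together with \eqref{ap1} for $|x_1-x_2|\le R$, give $\int|E_{\{1,2\},\emptyset}(t)|\,dz_1dz_2\le\eps^{\alpha/15}$. Hence
\[
\int\Big|\int\chi\,d\pi_t-\int\chi\,g_t\,dz\Big|^2dW(t)=\int\chi(z_1)\chi(z_2)E_{\{1,2\},\emptyset}\,dz_1dz_2+\frac1\mu\int\chi^2\rho_1\,dz\le2\eps^{\alpha/15}.
\]
Finally, by \eqref{ap1}, \eqref{ap2} and \eqref{scales}, the mass lost by $W$ is
\[
1-\rho_0(t)\le C\mu\sum_k2^{-\Lambda_k}+\frac{\lambda\mu^2}2\int_0^t\!\!\iint1_S\,\rho_2\le C\eps^{1/40}.
\]
Since $W(t)$ is dominated by the true law, the theorem follows from the Schwarz inequality.\qed

\section{Absence of focusing}

In this section we prove Proposition \ref{NF}. The idea is to change the Hessian of $\Psi$ along several characteristics without moving any of them. Put
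\[
k=80,\qquad r=\eps^\alpha,\qquad h_1=V^{-2},\qquad\vartheta=(rh_1)^{5k}.
\]
We call $w$ \emph{weakly degenerate} if it satisfies the definition of degeneracy with $2V$ and $2\kappa$ in place of $V$ and $\kappa$.

\begin{lm}\label{kpoint}
Fix $s\ge1/\gamma$, $x$, $\Pi$, and points $w_1,\dots,w_k\in\Pi$ with $|w_l|\le2V$, at mutual distances at least $r$. Let $\mathcal D$ be the set of $\Psi$ with $\|\Psi\|\le K_0$ for which every $w_l$ is weakly degenerate. Then $\QQ(\mathcal D)\le C\kappa^{k/4}$.
\end{lm}

\begin{proof}
Let $x_l(u)=X(u;s,x,w_l)$. For $h_1\le s-u\le3h_1$ and $\|\Psi\|\le K_0+2$, these points are at mutual distances at least $rh_1/2$ on the torus. Fix nonzero smooth functions $q_1,q_2\ge0$ supported in $(1,2)$ and $(2,3)$. Let $\theta=(\theta_l^1,\theta_l^2)_{l\le k}$ be a family of symmetric matrices of norm at most $\vartheta$, and put
\[
H_l(u)=\sum_{i=1,2}q_i\Big(\frac{s-u}{h_1}\Big)\theta_l^i .
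\]
With $S(y)=(\sin(2\pi y_i)/2\pi)_{i\le3}$ and $d(y)=\sum_i\sin^2\pi y_i$, define
\[
\psi_\theta(u,y)=-\frac12\sum_lS(y-x_l(u))\cdot H_l(u)S(y-x_l(u))\prod_{l'\ne l}\frac{d(y-x_{l'}(u))^2}{d(x_l(u)-x_{l'}(u))^2}.
\]
At $y=x_l(u)$ this function has zero gradient and Hessian $-H_l(u)$. It is a trigonometric polynomial in $y$ of bounded degree. By the choice of $\vartheta$, its coefficients and their time derivatives are $o(1)$. If $\|\Psi(u)\|_{C^3}$ reaches $K_0+2$ as $u$ decreases from $s$, we freeze $\psi_\theta$ from then on. This does not happen when $\Psi+\psi_\theta\in\mathcal D$.

The time reversal of $\xi$ has the same law as $\xi$, and $\psi_\theta$ is adapted to the reversed process. Girsanov's theorem and the Schwarz inequality therefore give
\begin{equation}\label{girs}
\QQ(\mathcal D)\le C\,\QQ\{\Psi+\psi_\theta\in\mathcal D\}^{1/2}\qquad\text{for each }\theta .
\end{equation}

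Now fix $\Psi$ with $\|\Psi\|\le K_0+1$, and let $\theta$ be uniformly distributed. Adding $\psi_\theta$ does not change the characteristics $x_l$. For a unit vector $e$, the variation $Y=\partial_wX\,e$ along $x_l$ solves
\[
\ddot Y=(\nabla F(u,x_l)+H_l(u))Y,\qquad Y(s)=0,\quad\dot Y(s)=e .
\]
Let $u_1=s-3h_1$. Up to errors $O(h_1^2|\delta\theta_l|)$, the differential of $(h_1^{-2}\dot Y(u_1),-h_1^{-3}Y(u_1))$ with respect to $\theta_l$ is
\[
\sum_{i=1,2}\Big(\int yq_i(y)\,dy\ \,\delta\theta_l^ie,\ \int(3-y)\,yq_i(y)\,dy\ \,\delta\theta_l^ie\Big).
\]
The ratio of the second moment to the first lies in $(1,2)$ for $i=1$ and in $(0,1)$ for $i=2$, so the $2\times2$ matrix of moments is invertible. Let each $\theta_l^i$ vary only in the three directions orthogonal to the kernel of $\theta\mapsto\theta e$. On each such six-dimensional slice, $\theta_l\mapsto(Y,\dot Y)(u_1)$ is injective, with Jacobian at least $ch_1^{15}$.

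For $u\le u_1$, the linear map $(Y,\dot Y)(u_1)\mapsto(Y,\dot Y)(u)$ does not depend on $\theta$, and it and its inverse are bounded. So, for fixed $u$ and $e$, the probability that $|Y(u)|\le C\kappa$ is at most $C\kappa^3h_1^{-15}\vartheta^{-6}$. A net of mesh $\kappa$ in $u$ and in the directions $e$ parallel to $\Pi$ has $C\kappa^{-2}$ points. Hence $w_l$ is weakly degenerate with probability at most
\[
C\kappa h_1^{-15}\vartheta^{-6}\le V^C\kappa\,\eps^{-2400\alpha}\le\kappa^{1/2}.
\]
This event depends only on $\theta_l$. Thus $\Psi+\psi_\theta\in\mathcal D$ for at most a fraction $\kappa^{k/2}$ of the $\theta$'s. Averaging the square of \eqref{girs} over $\theta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{NF}]
Fix $s,x,\Pi$, and let $m$ be the area of the weakly degenerate points. If $m\ge\eps^\alpha$, then $r^2\ll m$, so the $k$-tuples of such points at mutual distances at least $r$ have measure at least $m^k/2$. By Lemma \ref{kpoint} and Markov's inequality,
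\[
\QQ\{\|\Psi\|\le K_0,\ m\ge\eps^\alpha\}\le V^C\eps^{-k\alpha}\kappa^{k/4}\le\kappa^{19}.
\]
The triples $(s,x,\Pi)$ with $\Pi$ meeting the ball of radius $V$ form a seven-dimensional family. It has a net of mesh $\kappa^2$ with at most $V^C\kappa^{-14}$ points. The matrix $\partial_wX$ is Lipschitz in $(s,x,w)$, with constant $CV$ for $|w|\le2V$. So a rigid motion of the plane carries the degenerate points of any triple into weakly degenerate points of a nearby triple of the net, chosen with a time not smaller than $s$. A union bound over the net concludes the proof.
\end{proof}

\section{Propagation of chaos}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\cX$ is separable, so we may restrict $U$ to a ball in $\Omega$ on which the constants of Lemma \ref{open} are uniform. Since $\EE N\le\mu\int f_0$, we may also restrict to $N\le C\mu$ with $C$ large. On this event the potential \eqref{Psi} is bounded in $\cX$. Write $f=f^U$, $F=-\nabla\Psi$, and
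\[
y(t)=\int_0^t\|F(u)+\nabla(U+\phi*f)(u)\|_\infty\,du=\int_0^t\|\nabla\phi*(\pi_u-f_u)\|_\infty\,du .
\]
Let $\mathcal A_t$ be the set of $\Psi$ with $\|\Psi\|\le K_0$ for which \eqref{enskog} has a solution on $[0,t]$ bounded by $K_0e^{-\beta\jb v^2}$. This solution $g$ is unique, so it is a function of $\Psi$. By Lemma \ref{pde}(c), we can choose $K_0$, $\beta$ and $c_0>0$ so that, on our event,
\begin{equation}\label{boot}
\eps+y(t)\le c_0\quad\Longrightarrow\quad\Psi\in\mathcal A_t\ \text{ and }\ \|g_t-f_t\|_{L^1}\le C(\eps+y(t)).
\end{equation}

Put $\Delta(t)=1_{\mathcal A_t}(\Psi)\min(1,\dist(\pi_t,g_t))$. This is a function of $(Z(0),\Psi)$. Apply Theorem \ref{driven} to the indicators of the cells of a fine finite partition of a large ball in phase space, and to the complement of that ball. Together with Proposition \ref{NF}, this gives $\sup_t\EE_\QQ\Delta(t)\to0$. By Lemma \ref{entropy},
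\begin{equation}\label{Delta}
\sup_t\EE_\PP\Delta(t)\to0 .
\end{equation}
As long as $\eps+y(t)\le c_0$, \eqref{boot} gives
\[
\dot y(t)\le C\dist(\pi_t,f_t)\le C\big(\Delta(t)+\eps+y(t)\big).
\]
By Gronwall's lemma, $y(t)\le C(\eps+\int_0^T\Delta)$ for those times. By \eqref{Delta} the right side tends to zero in probability. So, outside an event of vanishing probability, the condition in \eqref{boot} holds up to time $T$, and for all $t$
\[
\dist(\pi_t,f_t)\le C\Big(\Delta(t)+\eps+\int_0^T\Delta\Big).
\]
The theorem now follows from \eqref{Delta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol}]
Every ball around $U_0$ has positive probability for $U_0+\xi$. Take a ball of radius $\delta$ contained in $\Omega$. By Theorem \ref{main}, for all small $\eps$ it contains a potential $U$ for which $\EE\int_0^T\min(1,\dist(\pi_t,f_t^U))\,dt\le\delta$. Let $\delta\to0$ slowly with $\eps$, and use the continuity of $U\mapsto f^U$ and the tightness of $N/\mu$.
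\end{proof}

\begin{remark}
The randomness of $U$ was used twice: in Lemma \ref{entropy} to absorb the collective force, and in Proposition \ref{NF} to exclude focusing. Theorem \ref{driven}, where molecular chaos is established, concerns a fixed force. It remains open whether the VBE holds for long times for every individual $U\in\Omega$ whose self-consistent field is non-focusing.
\end{remark}

\appendix
\section{Properties of the kinetic equation}

\begin{lm}\label{pde}
Consider forces with $|F|,|\nabla F|\le K$.
\begin{itemize}
\item[(a)] For $\eps\ge0$, equation \eqref{enskog} has at most one solution with a Gaussian bound.
\item[(b)] If $f$ is such a solution for $\eps=0$, then $|\nabla_{x,v}f|$ has a Gaussian bound. Its constants depend only on $K$, $T$, $f_0$ and the bound on $f$.
\item[(c)] Let $f$ be as in (b), for a force $\bar F$, and put $y(t)=\int_0^t\|F-\bar F\|_\infty$. There are $c_0,c,C>0$, with the same dependence, such that if $\eps+y(t)\le c_0$, then \eqref{enskog} has a solution on $[0,t]$ with $|g_u-f_u|\le C(\eps+y(u))e^{-c\jb v^2}$.
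\end{itemize}
\end{lm}

\begin{proof}
Take $\beta$ small compared with the Gaussian decay of the given functions. Put $b(t)=\beta e^{-(1+K)t}$ and $\|d\|_t=\sup|d|e^{b(t)\jb v^2}$. By energy conservation,
\[
|\cC_\eps(d\otimes d')|\le C\jb ve^{-b\jb v^2}\|d\|_t\|d'\|_t .
\]
Given $A$, choose $L$ such that $A\jb v\le(b\jb v^2+L)/2$. Along any characteristic $\frac d{dt}(b\jb v^2)\le-b\jb v^2$, and so
\begin{equation}\label{half}
e^{b(t)\jb{v(t)}^2-Lt}\int_0^tA\jb{v(u)}\,e^{-b(u)\jb{v(u)}^2+Lu}\,du\le\frac12 .
\end{equation}
Thus a term bounded by $A\jb ve^{-b\jb v^2}\|d\|_u$, integrated along characteristics, has norm at most $1/2$ for the norm $\sup_ue^{-Lu}\|d\|_u$. Applying this to the difference of two solutions proves (a).

For (b), take two characteristics $z,z'$. Since $\cC_0$ commutes with translations in $x$ and $v$, the derivative of $f(z)-f(z')$ is $\cC_0(f\otimes f-\tilde f\otimes\tilde f)(z)$, where $\tilde f$ is the translate of $f$ by $z'-z$. Apply \eqref{half} to the quotient $(f(z)-f(z'))/(|z-z'|+\delta)$ on pairs with $|z-z'|\le1$. We follow a pair backwards until time $0$, or until its distance reaches $1$. At that moment the quotient is controlled by $\nabla f_0$ or by the bound on $f$. The distance changes by at most a factor $e^{CT}$, which only enlarges $A$. The resulting bound is uniform in $\delta>0$.

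For (c), the difference $d=g-f$ must solve, along the characteristics of $F$,
\[
D_ud=\cC_\eps(f\otimes d+d\otimes f+d\otimes d)+(\cC_\eps-\cC_0)(f\otimes f)-(F-\bar F)\cdot\nabla_vf,\qquad d(0)=0 .
\]
By (b), the last two terms have norm at most $C(\eps+\|F-\bar F\|_\infty)$. By \eqref{half}, if $c_0$ is small the integral form of this equation is a contraction on a ball in which $\|d\|_u\le1$. Its fixed point satisfies the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{open}]
Let $U_0\in\Omega$, with total force $\bar F$, and take $K$ large. For $F$ uniformly close to $\bar F$, parts (b) and (c) with $\eps=0$ give solutions $f[F]$ with uniform Gaussian bounds on $f[F]$ and its gradient. Applying (c) around each of them, we get for $F,F'$ close to $\bar F$
\[
\|f[F]_t-f[F']_t\|_{L^1}\le C\int_0^t\|F-F'\|_\infty .
\]
Hence $F\mapsto-\nabla(U+\phi*f[F])$ is a contraction for the norm $\sup_te^{-Lt}\|\cdot\|_\infty$ when $L$ is large. If $U$ is close to $U_0$, this map preserves a small ball around $\bar F$, as well as the bound $K$. Its fixed point gives $f^U$ and depends continuously on $U$. The same inequality and Gronwall's lemma give uniqueness.
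\end{proof}

\end{document}
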